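\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Ob}{\mathrm{Obj}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cO}{\mathcal{O}}
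\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Coherent Sheaves on Moduli Stacks, Spherical Objects and Categorification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct 2-representations of symmetric Kac-Moody algebras on derived categories of coherent sheaves on moduli stacks of objects in any dg category of finite type. The functors are Hecke modifications along spherical objects. The stacks need not be smooth or symplectic, and we show that the duality condition we impose on their points is necessary. The parameters of the 2-category are determinants of Yoneda pairings, and all homogeneous parameters occur. The 2-representations on quiver varieties conjectured by Cautis, Kamnitzer and Licata are a special case.
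\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Categorification via Hecke correspondences}

Nakajima \cite{Nak98} made a Kac-Moody algebra $\g$ act on the homology of quiver varieties by means of Hecke correspondences, which add or remove one simple module. Cautis, Kamnitzer and Licata \cite{CKL} lifted this action to derived categories of coherent sheaves. Their main theorem says that, for a graph without loops or multiple edges, suitable line bundles on the Hecke correspondences define a geometric categorical $\g$ action. In particular the resulting functors $\E_i,\F_i$ satisfy the relations of $U_q(\g)$ up to isomorphism. They conjectured that these functors underlie a representation of the 2-category $\cU_Q(\g)$ of Khovanov-Lauda \cite{KL} and Rouquier \cite{R}.

We show that this stronger structure exists far beyond quiver varieties. It comes from one property of the simple modules, namely that they are spherical of dimension two.

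\subsection{Earlier work}

For $\g=\sltwo$ the conjecture follows from \cite{CKL2} and \cite{CL}. Cautis \cite{C} proved it for $\mathfrak{sl}_n$. In other simply-laced types he obtained the relations modulo certain ``transient'' maps, for parameters $Q$ that the argument does not identify. Webster \cite{W} constructed 2-representations on quantized quiver varieties.

Outside the world of quivers, Nakajima \cite{Nak03} and Yoshioka \cite{Y} constructed Lie algebra actions on the homology of smooth moduli spaces of sheaves on surfaces. Addington and Takahashi \cite{AT} categorified Nakajima's $\sltwo$ action for K3 surfaces of Picard rank one, and proposed categorifying Yoshioka's actions of higher rank. In both \cite{CKL} and \cite{AT} the varieties are smooth and symplectic, and deformations of them are an essential part of the construction.

\subsection{2-representations on moduli stacks}

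Let $\cT$ be a dg category of finite type, for example that of perfect complexes on a smooth projective variety. Let $\{S_i\}_{i\in I}$ be 2-spherical objects such that $\Ext^*(S_i,S_j)$ is concentrated in degree $1$ for $i\neq j$. Their Euler form is a symmetric generalized Cartan matrix, which defines $\g$. Consider the derived stack of objects $E$ for which every $\RHom(S_i,E)$ lies in degrees $1$ and $2$, or any open substack of it that is closed under Hecke modifications.

Our main result (Theorem \ref{thm:main}) is that the Hecke functors form a 2-representation of $\cU_Q(\g)$ on the derived category of this stack, with explicit $Q$. We do not assume that $\cT$ is Calabi-Yau or that $\RHom(\bigoplus S_i,\bigoplus S_i)$ is formal. The stack may have arbitrary singularities and stabilizers. Serre duality is needed only for pairs $(S_i,E)$ and $(S_i,S_j)$, and Theorem \ref{thm:converse} shows that it cannot be dropped for the former.

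For instance, on \emph{any} smooth projective surface, the Kac-Moody algebra of all $(-2)$-curves acts on the derived moduli stacks of stable one-dimensional sheaves with $\chi=\pm1$. Here $Q$ records the restriction of the canonical bundle to the union of the curves. Already for rational surfaces this gives parameters that do not arise from Nakajima varieties (section \ref{sec:examples}).

The proof has two main steps. First we find the quiver Hecke algebra as an Ext algebra in a categorical Hall algebra of the kind introduced in \cite{PS,DPS}. This is a coherent analogue of the computation in \cite{VV}, and it uses a weight argument of the type developed in \cite{HL}. Second, we transport the $\sltwo$ relations from cotangent bundles of Grassmannians. The idea of reducing to these varieties is taken from \cite{CKL}. Since there is no quiver to modify, we compare the two sides through the stack of modules over $\RHom(S_i,S_i)$.

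\section{2-representations}

\subsection{The 2-category $\cU_Q(\g)$}\label{sec:U}

Let $(c_{ij})_{i,j\in I}$ be a symmetric generalized Cartan matrix, with $I$ possibly infinite. Let $\g$ be its Kac-Moody algebra, with weight lattice $X$, linearly independent simple roots $\alpha_i$, and coroots $h_i$. For $i\ne j$ put $m_{ij}=-c_{ij}$. Fix homogeneous polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ of degree $m_{ij}$ in which $u^{m_{ij}}$ and $v^{m_{ij}}$ have non-zero coefficients.

A \textbf{2-representation of $\cU_Q(\g)$} consists of categories $D(\lambda)$ for $\lambda\in X$, functors $\E_i:D(\lambda)\to D(\lambda+\alpha_i)$ with right adjoints $\F_i$, and 2-morphisms
$$x:\E_i\to\E_i,\qquad \tau:\E_i\E_j\to\E_j\E_i.$$
Write $\eta,\varepsilon$ for the unit and counit, and $\sigma:\E_j\F_i\to\F_i\E_j$ for the mate of $\tau$. Numbering factors from the left, we require the following.
\begin{enumerate}
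\item[(R1)] $\tau x_1-x_2\tau=x_1\tau-\tau x_2=\delta_{ij}$ on $\E_i\E_j$.
\item[(R2)] On $\E_i\E_j$ we have $\tau^2=0$ if $i=j$, and $\tau^2=Q_{ij}(x_1,x_2)$ otherwise.
\item[(R3)] On $\E_i\E_j\E_k$, the difference $\tau_1\tau_2\tau_1-\tau_2\tau_1\tau_2$ equals $\frac{Q_{ij}(x_1,x_2)-Q_{ij}(x_3,x_2)}{x_1-x_3}$ if $i=k\ne j$, and is zero otherwise.
\item[(R4)] On $D(\lambda)$, with $n=\la h_i,\lambda\ra$, the following map $\rho$ is invertible:
\begin{align*}
\big(\sigma,\ \varepsilon\circ(x^r\F_i)\big)_{0\le r<n}&:\E_i\F_i\to\F_i\E_i\oplus \mathrm{id}^{\oplus n}&&\text{if }n\ge0,\\
\big(\sigma,\ (\F_ix^r)\circ\eta\big)_{0\le r<-n}&:\E_i\F_i\oplus \mathrm{id}^{\oplus -n}\to\F_i\E_i&&\text{if }n\le0.
\end{align*}
\item[(R5)] $\sigma:\E_j\F_i\to\F_i\E_j$ is invertible for $i\ne j$.
\end{enumerate}
This is Rouquier's presentation. By the main theorem of Brundan \cite{B} it defines the same 2-category as that of Khovanov-Lauda. Relations (R1)--(R3) define the quiver Hecke algebras.

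Our 2-morphisms will be natural transformations of even cohomological degree, since odd ones obey the interchange law only up to sign. To arrange this we shift the functors. Order $I$, choose a base point $\lambda_0$ in each coset of the root lattice, and put
$$\epsilon_i\Big(\lambda_0+\sum_j n_j\alpha_j\Big)=\sum_{j<i}m_{ij}n_j .$$
The functor $\E_i$ on $D(\lambda)$ will carry the shift $[\epsilon_i(\lambda)]$. Degrees of morphisms are always quoted before this shift.

\subsection{Notation and standard facts}

We work over $\C$. Stacks, fibre products and functors are derived, and ``point'' means geometric point. We write $\Dqc$ for quasi-coherent complexes, $D^b$ for locally bounded complexes with coherent cohomology, and $\Perf$ for perfect complexes. For any map $f$ of prestacks, $f_*$ is the right adjoint of $f^*$. We use the following facts from \cite{GR}.
\begin{enumerate}
\item[(F1)] Pushforward along a representable quasi-compact quasi-separated map satisfies base change and the projection formula.
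\item[(F2)] If $f$ is quasi-smooth then $f^!=f^*\otimes\omega_f$, where $\omega_f=\det\mathbb{L}_f[\operatorname{rank}\mathbb{L}_f]$. If $f$ is also proper and representable, then $f^*$ and $f_*$ preserve $D^b$ and $\Perf$, and $(f_*,f^!)$ is an adjunction compatible with base change. Passing to right adjoints in (F1), such an $f^!$ commutes with arbitrary pushforwards in cartesian squares.
\item[(F3)] Let $\iota:Z'\to Z$ be a closed immersion with perfect normal complex $N=(\mathbb{L}_\iota[-1])^\vee$. For $H$ bounded below, the local cohomology of $H$ along $Z'$ has an exhaustive increasing filtration, natural in $H$, with subquotients $\iota_*(\Sym^dN\otimes\iota^!H)$ for $d\ge0$. It comes from the infinitesimal neighbourhoods of \cite[vol.~II, ch.~9]{GR} and \cite[Theorem A.0.1]{HL}.
\end{enumerate}

\section{Categorical $\g$ actions on moduli stacks}

\subsection{Spherical collections}

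Let $\cT$ be a dg category of finite type. Let $\Ob$ be the stack whose $R$-points are the $\cT\otimes R$-modules that are perfect over $R$; we call its points \emph{objects}. By To\"en-Vaqui\'e \cite{TV}, $\Ob$ is locally geometric and locally of finite presentation, and its tangent complex at $E$ is $\RHom(E,E)[1]$. Families of objects are compact modules, and $\RHom$ between two families is a perfect complex that commutes with base change.

Let $S$ be an object with $\Ext^*(S,S)=\C\oplus\C[-2]$. We say that $S$ is \textbf{spherical for $E$} if the Yoneda pairings
$$\Ext^{2-p}(E,S)\times\Ext^p(S,E)\to\Ext^2(S,S)$$
are perfect for all $p$. This is an open condition on $E$. It holds for $E=S$, and if it holds for two terms of a triangle then it holds for the third.

\begin{Definition}
A \textbf{spherical collection} is a family of objects $\{S_i\}_{i\in I}$ over $\C$ such that $\Ext^*(S_i,S_i)=\C\oplus\C[-2]$ and, for $i\neq j$, $S_i$ is spherical for $S_j$ and $\Ext^p(S_i,S_j)=0$ unless $p=1$.
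\end{Definition}

Fix such a collection and put $c_{ij}=\chi(S_i,S_j)$. Choose a generator $x_i$ of $\Ext^2(S_i,S_i)$. For $a\in\Ext^1(S_j,S_i)$ and $b\in\Ext^1(S_i,S_j)$ write $ab=\beta_i(a,b)x_i$ and $ba=\beta_j(a,b)x_j$. After choosing bases, set
\begin{equation}\label{eq:Q}
Q_{ij}(u,v)=\det(u\beta_i+v\beta_j).
\end{equation}
Both forms are non-degenerate, so these polynomials are as in section \ref{sec:U}. We may also multiply $Q_{ij}$ and $Q_{ji}$ by a common non-zero scalar.

\subsection{Admissible stacks}

\begin{Definition}
A family of open substacks $\M(\lambda)\subset\Ob$, $\lambda\in X$, is \textbf{admissible} if the following hold for all $i$ and all points $E$ of $\M(\lambda)$.
\begin{enumerate}
\item[(A1)] $\RHom(S_i,E)$ lies in degrees $1,2$, and $\la h_i,\lambda\ra=-\chi(S_i,E)$.
\item[(A2)] $S_i$ is spherical for $E$.
\item[(A3)] The fibre of any non-zero map $E\to S_i$ lies in $\M(\lambda+\alpha_i)$. The middle term of any non-split triangle $E\to E''\to S_i$ lies in $\M(\lambda-\alpha_i)$.
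\end{enumerate}
\end{Definition}

Conditions (A1) and (A2) imply
\begin{enumerate}
\item[(A2$'$)] $\RHom(E,S_i)$ lies in degrees $0,1$.
\end{enumerate}
The long exact sequences show that the modifications in (A3) preserve (A1) and (A2). So if $I$ is finite, the stacks of \emph{all} objects satisfying (A1) and (A2) form an admissible family.

\subsection{The Hecke correspondences}

Let $\B_i(\lambda)$ be the stack of triangles
$$E'\to E\to S_i\otimes L,\qquad E\in\M(\lambda),\quad E'\in\M(\lambda+\alpha_i),$$
where $L$ is a line bundle on the base. Let $s$ and $t$ send a triangle to $E'$ and $E$. By (A1) and (A3), $s$ is the projectivization of $\RHom(S_i,E')[1]$ and $t$ is the projectivization of $\RHom(E,S_i)$. These complexes have amplitude $[0,1]$, so $s$ and $t$ are proper, representable and quasi-smooth.

Put $\delta_i(E)=\det\RHom(S_i,E)$, and define
$$\E_i=s_*\big(\delta_i(E')\otimes L\otimes t^*(-)\big)[\epsilon_i(\lambda)]:\Dqc(\M(\lambda))\to\Dqc(\M(\lambda+\alpha_i)).$$
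Let $\F_i$ be its right adjoint.

\subsection{Quiver varieties}\label{sec:quiver}

Take a finite graph without loops, with vertex set $I$, and a framing vector $w$. Choose $z_h\in\C^\times$ for each oriented edge $h$. Let $\cT$ be the dg path algebra on the vertices $I\sqcup\{\infty\}$ with an arrow $B_h$ for each $h$, with $w_i$ arrows in each direction between $i$ and $\infty$ (written collectively $B_{p(i)},B_{q(i)}$), and with a loop $\xi_i$ of degree $-1$ at each $i\in I$, where
$$d\xi_i=\sum_{in(h)=i}z_hB_hB_{\bar h}+B_{q(i)}B_{p(i)}.$$
Let $S_i$ be the simple module at $i$. For a module $E=(V,B)$ we have
$$\RHom(S_i,E)=[V_i\to N_i\to V_i],\qquad \RHom(E,S_i)=[V_i^*\to N_i^*\to V_i^*],$$
where $N_i$ is the sum of the neighbouring spaces. The Yoneda pairing of these complexes is given termwise by the evident pairings weighted by the $z_h$, so it is perfect. Hence the $S_i$ form a spherical collection, with
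\begin{equation}\label{eq:Qquiver}
Q_{ij}(u,v)=\prod_{h:j\to i}(z_hu+z_{\bar h}v).
\end{equation}

For $\lambda=\sum w_i\Lambda_i-\sum v_i\alpha_i$, let $\M(\lambda)$ be the stack of modules of dimension $(v,1)$ having no non-zero submodule that vanishes at $\infty$. This property passes to submodules and to non-split extensions of $S_i$ by such modules, so the family is admissible. If $z_h=\pm1$ is given by an orientation, then $\M(\lambda)=Y(\lambda)\times B\Gm$, where $Y(\lambda)$ is the Nakajima variety. After trivializing $V_\infty$,
$$\delta_i(E')\otimes L=\det V_i\otimes\det V_i'\otimes\bigotimes_{in(h)=i}\det V_{out(h)}^{-1}.$$
This is the line bundle that defines $\E_i$ in \cite{CKL}.

\subsection{Main results}

\begin{Theorem}\label{thm:main}
For every spherical collection and every admissible family, the functors $\E_i,\F_i$ extend to a 2-representation of $\cU_Q(\g)$ on the categories $\Dqc(\M(\lambda))$, with $Q$ given by \eqref{eq:Q}. It restricts to $D^b(\M(\lambda))$ and to $\Perf(\M(\lambda))$.
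\end{Theorem}

By \eqref{eq:Qquiver}, when $I$ is finite every 2-category of section \ref{sec:U} arises in this way. The functors are still defined when (A2) is weakened to (A2$'$), but the theorem then has a converse.

\begin{Theorem}\label{thm:converse}
Suppose that $\{\M(\lambda)\}$ satisfies \textup{(A1)}, \textup{(A2$'$)} and \textup{(A3)}, and that $\E_i,\F_i$ extend to a 2-representation. Then $S_i$ is spherical for every $\C$-point $E$ of $\M(\lambda)$ with $\RHom(S_i,E)\neq0$.
\end{Theorem}

Specializing Theorem \ref{thm:main} to section \ref{sec:quiver} gives the conjecture of \cite{CKL}, with multiple edges allowed.

\begin{Corollary}\label{cor:quiver}
For any finite graph without loops, the kernels of \cite{CKL} define, up to shifts, a graded 2-representation of $\cU_Q(\g)$ on the $\C^\times$-equivariant derived categories of the Nakajima varieties $Y(\lambda)$. Here $Q_{ij}=\pm(u-v)^{m_{ij}}$ and the grading shift is $\la1\ra=[1]\{-1\}$.
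\end{Corollary}

\begin{Remark}
The divided power, commutator and Serre isomorphisms of \cite{CKL} hold in any idempotent complete 2-representation. A geometric categorical action also includes deformations of the varieties, whose purpose is to produce 2-morphisms. We construct the 2-morphisms directly, and make no claim about deformations of a general $\M(\lambda)$.
\end{Remark}

Sections \ref{sec:basic}--\ref{sec:rank2} prove Theorem \ref{thm:main} and Corollary \ref{cor:quiver}. Section \ref{sec:converse} proves Theorem \ref{thm:converse}.

\section{The basic relations}\label{sec:basic}

In this section and the next we use (A2$'$) but not (A2).

\subsection{Adjunctions}

Let $n=\la h_i,\lambda\ra$. The complex $\RHom(S_i,E')[1]$ has rank $n+2$, so the Euler sequence gives $\omega_s=\delta_i(E')\otimes L^{n+2}[n+1]$. Thus
$$\F_i=t_*\big(L^{n+1}\otimes s^*(-)\big)[n+1-\epsilon_i(\lambda)].$$
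By (F2), both $\E_i$ and $\F_i$ preserve colimits, $D^b$ and $\Perf$.

\subsection{Stacks of flags}\label{sec:hall}

Let $\fS_i^{(r)}\subset\Ob$ be the open substack of objects isomorphic to $S_i^{\oplus r}$. It is quasi-smooth, with classical truncation $B\GL_r$ and obstruction space $\mathfrak{gl}_r$. In particular $\fS_i:=\fS_i^{(1)}$ is $\Spec\C[\xi]\times B\Gm$ with $\deg\xi=-1$, and
$$\Ext^*_{\fS_i}(\cO_{B\Gm},\cO_{B\Gm})=\Sym\big(\Ext^2(S_i,S_i)[-2]\big)=\C[x_i].$$
This class will be the 2-morphism $x$.

For a word $\bi=(i_1,\dots,i_n)$ of weight $\alpha=\sum\alpha_{i_a}$, let $\Fl_\bi$ be the stack of chains $0=V_0\to V_1\to\dots\to V_n$ whose successive cones $W_a$ lie in $\fS_{i_a}$. The map
$$\gr:\Fl_\bi\to\fS_\bi:=\prod_a\fS_{i_a}$$
is a tower of total spaces of the complexes $\RHom(W_a,V_{a-1})[1]$, so it is quasi-smooth. Let $\pi$ send a chain to $V_n$. This object belongs to the extension closure $\mathcal N$ of the $S_i$, which is an abelian category of finite length with simple objects $S_i$.

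\begin{Lemma}
There is a quasi-smooth open substack $\fV_\alpha\subset\Ob$, containing all objects of $\mathcal N$ of class $\alpha$, such that $\pi:\Fl_\bi\to\fV_\alpha$ is proper and representable for every $\bi$ of weight $\alpha$.
\end{Lemma}
\begin{proof}
We use induction, starting from $\fV_0=\{0\}$. Consider the open locus of $V$ such that $\RHom(V,V)$ lies in degrees $[0,2]$ and $\Ext^{<0}(V,S_j)=0$ for $j$ in the support of $\alpha$. Over it, the stack of pointwise non-zero maps $V\to W$ with $W\in\fS_j$ is proper and representable: locally on the base, its truncation is a closed subscheme of a projective bundle. Remove the image of the closed locus where the fibre of $V\to W$ is not in $\fV_{\alpha-\alpha_j}$. No object of $\mathcal N$ of class $\alpha$ is removed, since a non-zero map to a simple object is surjective. Over what remains, $\pi$ is a composite of proper representable maps.
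\end{proof}

Let $T=\Gm^n$, and let $L_a$ be the weight one line bundle on $\fS_{i_a}$. For $G\in D^b(\fS_\bi)$ of $T$-weight zero, put
$$\mathrm{Ind}_\bi(G)=\pi_*(\cL_\bi\otimes\gr^*G),\qquad
\cL_\bi=\bigotimes_a\delta_{i_a}(V_{a-1})\otimes L_a\cong\bigotimes_aL_a^{\,1+\sum_{b>a}c_{i_ai_b}}.$$
Let $\cO_\bi=\mathrm{Ind}_\bi(\cO_{BT})$. It carries an action of $\Ext^*(\cO_{BT},\cO_{BT})=\C[x_1,\dots,x_n]$.

We now apply the usual construction of a categorical Hall algebra and its modules \cite{PS,DPS}, with a twist. For $\beta=\sum b_j\alpha_j$ put $\delta_\beta=\bigotimes\delta_j^{b_j}$. We regard determinants as ungraded line bundles. Then $\delta_\beta(V)$ is multiplicative in $\beta$ and in triangles, compatibly with filtrations.

Given $G$ on $\fV_\alpha$ and $G'$ on $\fV_\beta$, define $G*G'$ by pushing $\delta_\beta(V')\otimes(G\boxtimes G')$ forward to $\fV_{\alpha+\beta}$ from the stack of triangles $V'\to V\to V''$. Using the stack of maps $E'\to E$ with $E\in\M(\lambda)$, $E'\in\M(\lambda+\alpha)$ and cone in $\fV_\alpha$, define
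$$\Phi(G)=s_*\big(\delta_\alpha(E')\otimes\mathrm{cone}^*G\otimes t^*(-)\big).$$
We only apply these operations to the $\cO_\bi$ and their summands, so shrinking $\fV_\alpha$ has no effect. Since $\cO_\bi$ is pushed forward from $\Fl_\bi$, all base change maps that occur are isomorphisms by (F1).

A flag on the cone of $E'\to E$ is the same as a chain $E'=E_0\to\dots\to E_n=E$. The cone of $E_a\to E$ lies in $\mathcal N$, so $\Hom(S_j,E_a)=0$ for all $j$. Hence no step of the chain splits, and by (A3) each step is a Hecke modification. Base change therefore gives
$$\cO_\bi*\cO_\bj\cong\cO_{\bi\bj},\qquad\Phi(\cO_\bi)\circ\Phi(\cO_\bj)\cong\Phi(\cO_\bi*\cO_\bj).$$
The second isomorphism is natural in both variables. Both are associative, because every bracketing is computed on the same stack of longer chains.

Thus we have a 2-category $\mathbf H$ with objects $\lambda\in X$, whose 1-morphisms $\lambda\to\lambda+\alpha$ are shifts of the $\cO_\bi$ and whose 2-morphisms are Ext classes of even degree. The 2-functor $\Phi$ sends $\cO_i[\epsilon_i(\lambda)]$ to $\E_i$. It suffices to prove (R1)--(R3) in $\mathbf H$.

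\subsection{Divided powers}

\begin{Lemma}\label{lem:div}
For the word $(i,\dots,i)$ of length $r$, the complex $\cO_{i\cdots i}$ is a direct sum of $r!$ shifts of $\cO_{B\GL_r}\otimes\det^r$. For $r=2$ the shifts are $[1]$ and $[-1]$.
\end{Lemma}
\begin{proof}
The stack $\Fl_\bi\times_{\fS_\bi}BT$ is quasi-smooth. Its truncation is $\mathcal B/\GL_r$, where $\mathcal B$ is the flag variety, of dimension $d$. Its obstruction bundle consists of the endomorphisms that strictly lower the flag, so it is $\Omega^1_{\mathcal B}$. Hence its structure sheaf has cohomology $\Lambda^pT_{\mathcal B}$ in degree $-p$. Also $\cL_\bi=\det^r\otimes\omega_{\mathcal B}$ on the truncation.

It follows that $\cO_\bi$ is filtered by the objects $\det^r\otimes H^{d-p}(\mathcal B,\Omega^{d-p})[2p-d]$, on whose middle factors $\GL_r$ acts trivially. The shifts all have the same parity. By (F3) with $N=\mathfrak{gl}_r[-2]$, the sheaf $\cO_{B\GL_r}\otimes\det^r$ has no odd self-extensions. So the filtration splits.
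\end{proof}

\subsection{Hom spaces}

\begin{Proposition}\label{prop:hom}
Let $\bi,\bj$ be words of the same weight. Then $\Ext^*(\cO_\bi,\cO_\bj)$ has a filtration by graded $\C[x_1,\dots,x_n]$-bimodules, with one subquotient for each permutation $w$ taking $\bi$ to $\bj$. This subquotient is free of rank one, on a generator $g_w$ with
$$g_wx_a=x_{w(a)}g_w,\qquad \deg g_w=d(w):=-\sum_{a<b,\ w(a)>w(b)}c_{i_ai_b}.$$
If $\bi=\bj$, the piece for $w=1$ is a sub-bimodule.
\end{Proposition}

\begin{proof}
Let $Z=\Fl_\bi\times_{\fV_\alpha}\Fl_\bj$ be the stack of objects $V$ with two flags $V_\bullet$ and $V'_\bullet$. Base change and duality give
\begin{equation}\label{eq:homZ}
\RHom(\mathrm{Ind}_\bi G,\mathrm{Ind}_\bj G')=\RHom_Z\big(\mathrm{pr}_1^*(\cL_\bi\otimes\gr^*G),\ \mathrm{pr}_2^!(\cL_\bj\otimes\gr^*G')\big).
\end{equation}
The first argument is pseudo-coherent and the second is bounded below.

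We first stratify $Z$. The map $W_1=V_1\to V/V'_b$ is a section of $\RHom(W_1,V/V_b')$, which has amplitude $[0,2]$. Its derived zero locus $Z^{\le b}$ is therefore closed in $Z$, with this normal complex. On $Z^{\le b}$ we get a map $W_1\to W'_b$. At each point it is zero or invertible, and it is zero exactly on $Z^{\le b-1}$. Let $Z^b\subset Z^{\le b}$ be the open locus where it is invertible.

On $Z^b$, the object $\bar V=V/W_1$ inherits two flags of length $n-1$. Conversely, $V$ and its flags are recovered from an extension of $\bar V$ by $W_1$ together with a splitting over $\bar V'_{b-1}$. So $Z^b$ is the total space of $\RHom(\bar V/\bar V'_{b-1},W_1)[1]$ over $\fS_{i_1}\times\bar Z$, where $\bar Z$ is the analogue of $Z$ for the shorter words.

Repeating this, we stratify $Z$ by locally closed substacks $Z_w$, on which $W_a\cong W'_{w(a)}$. The stratum for $w=1$ is closed. Call a pair $a<b$ \emph{preserved} if $w(a)<w(b)$, and \emph{inverted} otherwise. By construction:
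\begin{itemize}
\item $\gr_w:Z_w\to\fS_\bi$ is a tower of total spaces of complexes, which together are filtered by the $\RHom(W_b,W_a)[1]$ for preserved pairs;
\item the normal complex $N_w$ of $Z_w$ is filtered by the $\RHom(W_a,W_b)$ for preserved pairs.
\end{itemize}

Now filter \eqref{eq:homZ} by local cohomology along the strata, and apply (F3). Both $\gr$ and $\gr_w$ are quasi-smooth, so by (F2) the subquotients are
$$\RHom_{Z_w}\big(\gr_w^*G,\ \gr_w^*w^*G'\otimes\Sym^dN_w\otimes\mathcal K\big),\qquad
\mathcal K=\cL_\bi^{-1}\otimes\cL_\bj\otimes\omega_{\gr_w}\otimes\omega_{\Fl_\bj/\fS_\bj}^{-1}.$$
Only inverted pairs contribute to $\mathcal K$. With $c=c_{i_ai_b}$, such a pair contributes $(L_b/L_a)^c$ to $\cL_\bi^{-1}\otimes\cL_\bj$ and $(L_a/L_b)^c[c]$ to the ratio of dualizing complexes. Hence $\mathcal K\cong\cO[-d(w)]$.

The pushforward of $\cO$ from the total space of a complex $\mathcal P$ is $\Sym\mathcal P^\vee$. So $\gr_{w*}\Sym^dN_w$ is filtered by products of symmetric powers of $\RHom(W_a,W_b)$ and $(\RHom(W_b,W_a)[1])^\vee$ with $a<b$. Both of these have the $T$-weight of $L_b/L_a$, which is positive on the cocharacter $(1,2,\dots,n)$. The weight zero part of $\gr_{w*}\Sym^dN_w$ is therefore $\cO$ for $d=0$, and vanishes for $d>0$.

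Thus $Z_w$ contributes exactly $\RHom(G,w^*G')[-d(w)]$, naturally in $G$ and $G'$. Take $G=G'=\cO_{BT}$. Naturality identifies the bimodule structure. The parity of $d(w)$ depends only on $\bi$ and $\bj$, so the long exact sequences break into short ones.
\end{proof}

After the shifts by $\epsilon_i$, all these Ext groups lie in even degrees.

\section{The quiver Hecke relations}\label{sec:KLR}

\subsection{Proof of (R1) and (R2) for $i=j$}

By Proposition \ref{prop:hom}, $\Ext^{-2}(\cO_{ii},\cO_{ii})$ is spanned by one element $\tau$, and $\tau^2=0$ for degree reasons. The identity commutes with $x_1$, so its image in the twisted quotient is zero, and it generates the sub-bimodule. Hence $1,\tau$ is a basis over $\C[x_1,x_2]$, and
$$\tau x_1-x_2\tau=k,\qquad \tau x_2-x_1\tau=k'$$
for scalars $k,k'$. Comparing $\tau x_1x_2$ with $\tau x_2x_1$ gives $k'=-k$.

If $k=0$, then $\tau y\tau=0$ for every $y\in\Ext^*(\cO_{ii},\cO_{ii})$. But by Lemma \ref{lem:div}, $\tau$ is an isomorphism from one summand of $\cO_{ii}$ to a shift of the other, and taking $y$ to be its inverse gives $\tau y\tau=\tau$. So $k\neq0$, and we rescale $\tau$ to make $k=1$.

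\subsection{Proof of (R1) and (R2) for $i\ne j$}\label{sec:tauij}

Put $m=m_{ij}$, $U=\Ext^1(S_j,S_i)$ and $U'=\Ext^1(S_i,S_j)$. The sheaves $\cO_{ij}$ and $\cO_{ji}$ are line bundles on the closed substacks $U/T$ and $U'/T$ of $\fV_{\alpha_i+\alpha_j}$. Both substacks contain the origin $BT$, which is the object $S_i\oplus S_j$. Write $\cO^\circ$ for the structure sheaf of $BT$, suppressing twists by characters. We have restriction and Gysin maps
$$\cO_{ij}\xrightarrow{r}\cO^\circ\xrightarrow{g}\cO_{ji}[m],\qquad \cO_{ji}\xrightarrow{r'}\cO^\circ\xrightarrow{g'}\cO_{ij}[m].$$
The characters match, because $\cL_{ij}\otimes\cL_{ji}^{-1}$ is the determinant of the normal bundle of $BT$ in $U'/T$. Define $\tau=gr$ on $\cO_{ij}$ and $\tau=g'r'$ on $\cO_{ji}$. Relation (R1) is immediate from Proposition \ref{prop:hom}.

\begin{Lemma}
On $\cO_{ij}$, the map $\tau^2$ is a non-zero scalar multiple of $Q_{ij}(x_1,x_2)$.
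\end{Lemma}
\begin{proof}
By Proposition \ref{prop:hom}, $\tau^2=f(x_1,x_2)$ for a polynomial $f$.

The shifted tangent Lie algebra of $\Ob$ at $V$ is $\RHom(V,V)$ with the commutator bracket \cite[\S3]{BD}. Hence the Ext algebra of $\cO^\circ$, summed over twists by characters, is the enveloping algebra of $\Ext^{>0}(V,V)$ for $V=S_i\oplus S_j$, and this description is functorial in the pointed stack \cite[vol.~II]{GR}. Concretely, a minimal chart is the zero locus of a map $\Ext^1\to\Ext^2$ whose quadratic part is the Yoneda square, and we are using the usual Clifford description of the Ext algebra of its residue field. So $U$ and $U'$ generate exterior algebras, $x_1$ and $x_2$ are central, and, up to an overall sign,
$$ab+ba=\beta_i(a,b)x_1+\beta_j(a,b)x_2\qquad(a\in U,\ b\in U').$$

Let $a_p$ and $b_p$ be bases of $U$ and $U'$. Koszul resolutions on $U$ and $U'$ show that $rg'=a_1\cdots a_m$ and $r'g=b_1\cdots b_m$ up to non-zero scalars, and that $a_pr=0$. Moving each $a_p$ to the right, we get, up to non-zero scalars,
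$$r\tau^2=a_1\cdots a_mb_1\cdots b_m\,r=\det(x_1\beta_i+x_2\beta_j)\,r .$$

It remains to cancel $r$. Restriction to the zero section $\fS_{ij}\subset\Fl_{ij}$ is natural in $G$, so $r$ commutes with $x_1,x_2$. The map $\Fl_{ij}\to\fV_{\alpha_i+\alpha_j}$ is a quasi-smooth closed immersion with normal bundle $U'$. Hence $\RHom(\cO_{ij},\cO^\circ)$ is filtered by the $T$-invariant parts of $\C[x_1,x_2]\otimes\Lambda^pU'[-p]$. Only $p=0$ survives, so $\Ext^*(\cO_{ij},\cO^\circ)$ is free on $r$.
\end{proof}

For each $\lambda$ and $i<j$, rescale one of the two crossings so that $\tau^2=Q_{ij}$ on $\cO_{ij}$. Evaluating $\tau^3$ in two ways then gives $\tau^2=Q_{ji}$ on $\cO_{ji}$.

\subsection{Proof of (R3)}

Fix $\lambda$ and $\alpha$, and consider the algebra generated by the $x_a$, the $\tau_a$ and the idempotents of the words. It is torsion-free over $\C[x_1,\dots,x_n]$ by Proposition \ref{prop:hom}, and symmetric polynomials are central by (R1). So it embeds in its localization at the non-zero symmetric polynomials, where every non-zero polynomial is invertible.

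As in \cite{R}, let $\varphi_a=\tau_a$ where the letters $i_a,i_{a+1}$ differ, and $\varphi_a=1-(x_a-x_{a+1})\tau_a$ where they agree. Call $y$ a \emph{$w$-intertwiner} if $yx_a=x_{w(a)}y$ for all $a$. By (R1) and (R2), $\varphi_a$ is an intertwiner for the transposition $(a,a+1)$, and $\varphi_a^2$ is $Q_{i_ai_{a+1}}(x_a,x_{a+1})$ or $1$. In particular $\varphi_a$ is invertible after localizing. Non-zero intertwiners for distinct $w$ are linearly independent.

Substitute $\tau_a=(x_a-x_{a+1})^{-1}(1-\varphi_a)$ at equal letters. The difference of the two sides of (R3) becomes a non-zero rational function times $\varphi_1\varphi_2\varphi_1-\varphi_2\varphi_1\varphi_2$. So we must show that
\begin{equation}\label{eq:gamma}
\varphi_1\varphi_2\varphi_1=\gamma\,\varphi_2\varphi_1\varphi_2
\end{equation}
holds with $\gamma=1$. Suppose \eqref{eq:gamma} holds on one word for some scalar $\gamma$. Multiplying by $\varphi_a$ on the right and by $\varphi_{3-a}$ on the left shows that it holds with $\gamma^{-1}$ on the word obtained by exchanging the letters in positions $a,a+1$.

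For the words $iii$ and $iij$, Proposition \ref{prop:hom} shows that $\tau_1\tau_2\tau_1$ and $\tau_2\tau_1\tau_2$ lie in a one-dimensional space. Their difference is an intertwiner for the longest element $w_0$. But $\tau_1\tau_2\tau_1$ is not, since its expansion in the $\varphi_a$ has a non-zero term of length two. So the difference is zero. By the previous paragraph, this proves (R3) for all words with a repeated letter.

For distinct $i,j,k$, both sides of \eqref{eq:gamma} are non-zero elements of a one-dimensional space. So \eqref{eq:gamma} holds with a scalar $\gamma(\lambda;i,j,k)\in\C^\times$, which is alternating in $i,j,k$. Following an idea of \cite{C}, we remove it by a rescaling that depends on $\lambda$.

Consider the cubical complex with vertex set $X$ and edges in the directions $\alpha_i$. Its components are contractible, and $\gamma$ is a 3-cochain on it. We claim that $\gamma$ is a cocycle. On four distinct letters, the reduced expressions of the longest permutation, taken modulo commuting moves, form an octagon. Each expression sweeps out a 2-chain in the 4-cube. Each of the eight braid moves changes this chain by the boundary of a different facet, and multiplies the corresponding product of $\tau$'s by the value of $\gamma$ on that facet. The signed sum of these facets is a cycle, hence is the boundary of the 4-cube up to sign. Since the product of $\tau$'s is non-zero, going around the octagon proves the claim.

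Therefore $\gamma$ is the coboundary of a 2-cochain $f(\lambda;i,j)$. For $i\ne j$, divide the crossing of $\E_i\E_j$ at $\lambda$ by $f(\lambda;i,j)$. This preserves (R1) and (R2), hence also (R3) for repeated letters, and it makes $\gamma=1$. This completes the proof of (R3).

\begin{Corollary}
For each $\alpha$, the algebra $\bigoplus_{\bi,\bj}\Ext^*(\cO_\bi,\cO_\bj)$ is the quiver Hecke algebra of weight $\alpha$ with parameters \eqref{eq:Q}.
\end{Corollary}
\begin{proof}
The quiver Hecke algebra is spanned over the polynomials by products $\tau_w$, one for each word and permutation. Their images are linearly independent, being triangular with respect to the products $\varphi_w$. By Proposition \ref{prop:hom} the graded dimensions agree.
\end{proof}

\begin{Remark}\label{rem:graded}
In section \ref{sec:quiver}, everything is equivariant for the $\C^\times$ that scales the arrows. The classes $x$ and $\tau$ span one-dimensional Ext groups, so they are homogeneous. With the conventions of \cite{CKL}, $x$ has degree $\la2\ra$ because the moment map has weight $2$. By (R1), $\tau$ has degree $\la-2\ra$ for $i=j$. For $i\neq j$ it has degree $\la m_{ij}\ra$, because it involves the Gysin map for $m_{ij}$ coordinates of weight $1$.
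\end{Remark}

\section{The $\sltwo$ relations}\label{sec:sl2}

We now prove (R4). Fix $i$ and drop it from the notation. The shift $\epsilon_i$ is constant along $\alpha_i$-strings, and rescaling the components of $\rho$ does not affect its invertibility. So we may ignore shifts and normalizations.

\subsection{Cotangent bundles of Grassmannians}

For one vertex and $w=N$, section \ref{sec:quiver} gives $Y=\bigsqcup_vT^*\Gr(v,N)$ after trivializing $V_\infty$.

\begin{Lemma}\label{lem:Y}
The map $\rho$ is an isomorphism of kernels on $Y$.
\end{Lemma}
\begin{proof}
We work with $\C^\times$-equivariant kernels. By \cite{CKL2} (see also \cite[Theorem 2.2]{CKL}), $\E$ and $\F$ are biadjoint up to shifts, Hom spaces are finite-dimensional, and the source and target of $\rho$ are abstractly isomorphic. Only finitely many weights occur. The identity kernels have no endomorphisms of negative degree, and only scalars in degree zero. By \cite[Theorem 1.1]{CL}, under these hypotheses any homogeneous $x,\tau$ satisfying (R1)--(R3) extend to a representation of the Khovanov-Lauda 2-category, in which $\rho$ is invertible. Our $x,\tau$ qualify by section \ref{sec:KLR} and Remark \ref{rem:graded}.
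\end{proof}

\subsection{Formalism of Hecke spaces}

Let $A=\RHom(S,S)$. For degree reasons $A$ is formal, so $A\simeq\C[e]/e^2$ with $\deg e=2$, independently of $\cT$. Put $\Psi=\RHom(S,-)$.

Call an $A\otimes R$-module \emph{fibrewise free} if it is perfect and its fibres are direct sums of copies of $A$. The functor $\Psi$ identifies $\fS^{(r)}$ with the stack of fibrewise free modules of rank $r$, with inverse $S\otimes_A-$. To see this, note that $\fS^{(r)}$ has a smooth chart $\Spec R$ with $R$ bounded and $\pi_0R=\C$. On this chart the cone of $S\otimes_A\Psi V\to V$ has zero fibre, so it is zero. Since $V$ is compact, $\Psi V$ is then perfect.

Let $\fA_n(R)$ be the space of chains $M_0\to\dots\to M_n$ of $A\otimes R$-modules such that each $M_a$ is perfect over $R$ of amplitude $[1,2]$ and each cone is fibrewise free. These form a simplicial prestack.

\begin{Definition}
A \textbf{Hecke space} is a map of simplicial prestacks $P_\bullet\to\fA_\bullet$ such that $P_n\simeq P_0\times_{\fA_0}\fA_n$ for each of the $n+1$ vertex maps.
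\end{Definition}

We often write $P$ for $P_0$. Fibre products of Hecke spaces over $\fA_\bullet$ are Hecke spaces. On any Hecke space we can form the correspondence $\B$. Its two projections are the projectivizations of $M[1]$ and of $\RHom_A(M,A)=M^\vee[-2]$, so they are proper and quasi-smooth. With $\delta=\det M$, the formulas of sections \ref{sec:basic} and \ref{sec:KLR} define $\E,\F,x,\tau$ and $\rho$ on $\Dqc(P)$. Let $\sC$ be the cone of $\rho$, and $\sC^R$ its right adjoint.

\begin{Lemma}\label{lem:push}
If $f$ is a map of Hecke spaces, then $f_*\sC^R\cong\sC^Rf_*$.
\end{Lemma}
\begin{proof}
By (F1), $f^*$ commutes with $\Phi(G)$, naturally in $G$. So it commutes with $\E$, $x$ and $\tau$. By (F2), it commutes with $\F$, $\eta$ and $\varepsilon$. Hence $f^*\sC\cong\sC f^*$, and we pass to right adjoints.
\end{proof}

Let $\M=\bigsqcup_\lambda\M(\lambda)$. Let $\M_n$ be the stack of chains $E_0\to\dots\to E_n$ in $\M$ in which each step has cone in some $\fS^{(r)}$ and lowers the weight by $r\alpha_i$. The next lemma is where (A2) enters.

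\begin{Lemma}
The functor $\Psi$ makes $\M_\bullet$ a Hecke space. The same holds for $Y$.
\end{Lemma}
\begin{proof}
Let $E\in\M(R)$ and $V\in\fS^{(r)}(R)$. We claim that
$$\RHom(V,E)\to\RHom_A(\Psi V,\Psi E)\quad\text{and}\quad\RHom(E,V)\to\RHom_A(\Psi E,\Psi V)$$
are isomorphisms. Since $V$ lies in the thick subcategory generated by $S\otimes R$, we may take $V=S\otimes R$. Then the first claim is trivial and the second is (A2).

So a chain through $\Psi E$ lifts uniquely to a chain of objects through $E$. It remains to check, at points, that its terms lie in $\M$. The amplitude condition on the fibre of $E\to S^r$ says that the $r$ components are linearly independent in $\Hom(E,S)$. If $E_1$ is the fibre of the first component, that component spans the kernel of $\Hom(E,S)\to\Hom(E_1,S)$. So the others remain independent, and we can apply (A3) $r$ times. Extensions are treated in the same way, using $\Ext^1(S,E)$. For $Y$, note in addition that modifications do not change $V_\infty$.
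\end{proof}

\subsection{Thickened Grassmannians}

Fix a point $y:\Spec\kappa\to\M$, given by an object $E$, and work over $\kappa$. Let $K$ be the fibre of $E\to S\otimes\Hom(E,S)^*$. It is a point of $\M$, and $\Hom(K,S)=0$ because $\Ext^1(S,S)=0$. By (A1) and (A2),
$$\RHom(S,K)\cong\kappa^N[-1],\qquad\RHom(K,S)\cong\kappa^N[-1]$$
for some $N$. A subspace $U\subset\kappa^N=\Ext^1(S,K)$ defines an extension $K\to K_U\to S\otimes U$, and $E$ is of this form. We have
\begin{equation}\label{eq:orbit}
\Hom(K_U,S)=U^*,\qquad\Ext^1(S,K_U)=\kappa^N/U.
\end{equation}
So every modification of $K_U$ is some $K_{U'}$, compatibly with the maps from $K$.

\begin{Lemma}\label{lem:X}
There is a map of Hecke spaces $\fX\to\M$, where $\fX$ is a derived scheme with classical truncation $\bigsqcup_v\Gr(v,N)$, which sends $U$ to $K_U$.
\end{Lemma}
\begin{proof}
Put $K_0=K$, and let $K_{r+1}$ be the fibre of $K_r\to S\otimes\RHom(K_r,S)^\vee$. By induction, $\RHom(K_r,S)\cong\kappa^N[-r-1]$, and the cone of $K_{r+1}\to K_r$ is $S^N[r+1]$. For a family of objects $E'$ over $R$, set
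$$\cG(E')=\varprojlim_r\RHom(K_r,E')^\vee .$$
The cones of the transition maps lie in degrees tending to $-\infty$. Hence $\cG(E')$ is almost perfect and commutes with base change. The functor $\cG$ is exact and $\cG(S)=0$, so $\cG$ turns every chain in $\M_n$ into a chain of isomorphisms. The stack of pairs $(E'\in\M,\ \theta:\cG(E')\to R)$ is therefore a Hecke space. It is locally geometric, being the linear stack over $\M$ attached to an almost perfect complex.

For $E'\in\M$, the cone of $\cG(E')\to\RHom(K,E')^\vee$ lies in degrees $\le-2$. So when $R$ is discrete, $\theta$ is the same thing as a map $K\otimes R\to E'$. Let $\fX$ be the open locus where, for some $v$, the cone of this map is pointwise $S^v$ and the weight of $E'$ is that of $K$ minus $v\alpha_i$.

Over a discrete $R$ such a cone is $S\otimes U$ for a vector bundle $U$. The pair is then determined by a map $U\to R^N$, and $E'$ lies in $\M$ exactly when this map is injective on fibres. So the truncation of $\fX$ is $\bigsqcup_v\Gr(v,N)$, and in particular $\fX$ is a derived scheme. By \eqref{eq:orbit} it is closed under modifications, so it is a Hecke space.
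\end{proof}

\subsection{Proof of (R4)}

We show that $\sC^R(y_*\kappa)=0$. Take $Y=\bigsqcup_vT^*\Gr(v,N)$ over $\kappa$, with $N$ as above, and let $K^Y$ be its point with $v=0$. An $A$-module with cohomology in a single degree is determined by that cohomology, since all higher products vanish for degree reasons. Hence $\Psi K\cong\Psi K^Y$. This isomorphism defines a point $p_0$ of the Hecke space
$$P=\fX\times_{\fA}Y .$$
Lifting $K\to K_U$ gives points $p_U$ of $P$. By \eqref{eq:orbit} and uniqueness of lifts, the set of these points is closed under modifications. The map $f:P\to\fX\times Y$ sends $p_U$ to $(U,U)$, where the second $U$ lies on the zero section of $Y$. Let $\Delta\subset\fX\times Y$ be the closed subscheme formed by these pairs.

Choose $p=p_U$ lying over $y$, and put
$$H=f_*\sC^R(p_*\kappa)\in\Dqc(\fX\times Y).$$
The functor $\sC^R$ is built by finitely many cones and shifts from the identity and the right adjoints of $\E\F$ and $\F\E$. By (F2), each of these sends $p_*\kappa$ to the pushforward of a shifted line bundle from a proper quasi-smooth $\kappa$-scheme, which parametrizes successive modifications of $p$. These schemes map into $\Delta$ set-theoretically. So $H$ is a bounded coherent complex supported on $\Delta$.

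By Lemmas \ref{lem:push} and \ref{lem:Y}, the pushforward of $H$ to $Y$ is zero. Since $\Delta\to Y$ is finite, $H=0$. Pushing $H$ forward along $\fX\times Y\to\fX\to\M$ and using Lemma \ref{lem:push} again, we get $\sC^R(y_*\kappa)=0$.

By adjunction, $y^*\sC(G)=0$ for all $G$ and all points $y$. If $G$ is bounded above, then $\sC(G)$ is locally bounded above. On a noetherian derived affine chart, such a complex vanishes if its fibres at all geometric points vanish. So $\sC(G)=0$. Every $G$ is the colimit of its truncations $G^{\le n}$, and $\sC$ preserves colimits. Hence $\sC=0$, which is (R4).

\section{The rank 2 relation}\label{sec:rank2}

\subsection{Proof of (R5)}

Let $i\neq j$. Let $\B_{ij}$ be the stack of maps $E'\to E$ between objects of $\M$ with cone $(S_i\otimes L)\oplus(S_j\otimes L')$. Such a map factors through objects $E_1$ and $E_2$, where $E/E_1=S_i\otimes L$ and $E/E_2=S_j\otimes L'$. Let $a,b,c,d$ be the maps from $\B_{ij}$ to the Hecke correspondences that record
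$$E_2\to E,\qquad E'\to E_2,\qquad E_1\to E,\qquad E'\to E_1$$
respectively. We have four commutative squares
$$t_ja=t_ic,\qquad s_ib=s_jd,\qquad s_ja=t_ib,\qquad s_ic=t_jd .$$
The first two are cartesian. Indeed, there are no non-zero maps between $S_i$ and $S_j$. So a non-zero map $E\to S_j$ stays non-zero on $E_1$, and a non-zero class in $\Ext^1(S_i,E')$ stays non-zero in $\Ext^1(S_i,E_1)$. In particular $a,b,c,d$ are proper and quasi-smooth.

The stack $\B_{ij}$ is the pullback of the origin $BT$ of section \ref{sec:tauij}, and restriction and Gysin maps commute with base change. Suppress shifted line bundles, so that upper $!$ and upper $*$ agree. Then $\tau$ is a non-zero multiple of
$$s_{i*}t_i^*s_{j*}t_j^*\longrightarrow s_{i*}b_*a^*t_j^*\cong s_{j*}d_*c^!t_i^*\longrightarrow s_{j*}t_j^!s_{i*}t_i^* .$$
This is a pasting of four 2-cells, one for each square. Its mate $\sigma$ is the pasting of their mates, taken with respect to the functors in the $i$ direction:
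$$\begin{array}{l|l}
\text{2-cell}&\text{mate}\\ \hline
a^*t_j^*\cong c^*t_i^*& t_j^*t_{i*}\to a_*c^*\\
s_{i*}b_*\cong s_{j*}d_*& b_*d^!\to s_i^!s_{j*}\\
t_i^*s_{j*}\to b_*a^*& s_{j*}a_*\to t_{i*}b_*\\
d_*c^!\to t_j^!s_{i*}& c^!s_i^!\to d^!t_j^!
\end{array}$$
The first two mates are the base change isomorphisms of the two cartesian squares. The last two are the isomorphisms expressing that the other squares commute. The suppressed line bundles contribute further 2-cells, whose mates are invertible by the projection formula. So $\sigma$ is invertible. This completes the proof of Theorem \ref{thm:main}.

\subsection{Proof of Corollary \ref{cor:quiver}}

The category $\Dqc(Y(\lambda)\times B\Gm)$ decomposes into copies of $\Dqc(Y(\lambda))$ indexed by the central weight, and $\E_i$ lowers this weight by $\la h_i,\lambda\ra+1$. Put $\Lambda=\sum w_i\Lambda_i$. The copies of central weight $\frac12\big((\Lambda,\Lambda)-(\lambda,\lambda)\big)$ are therefore preserved by all $\E_i$ and $\F_i$. On them, the functors are given by the kernels of \cite{CKL} up to shifts, and our 2-morphisms are morphisms of kernels. They are homogeneous by Remark \ref{rem:graded}. Equality and invertibility of equivariant morphisms can be checked after forgetting $\C^\times$, so the corollary follows from Theorem \ref{thm:main}.

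\section{Necessity of the spherical condition}\label{sec:converse}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Drop the index $i$. As before, let $K$ be the fibre of $E\to S\otimes\Hom(E,S)^*$. It lies in $\M$ and satisfies $\Hom(K,S)=0$. It suffices to show that $S$ is spherical for $K$. Put
$$a=\dim\Ext^1(S,K),\qquad a'=\dim\Ext^2(S,K),\qquad b=\dim\Ext^1(K,S).$$
For each line $\ell\subset\Ext^1(S,K)$, condition (A2$'$) gives $\Ext^2(K_\ell,S)=0$. So composition with $\ell$ maps $\Ext^1(K,S)$ onto $\Ext^2(S,S)$. Hence $\Ext^1(S,K)\to\Ext^1(K,S)^*$ is injective, and we must show that $a'=0$ and $b\le a$.

Let $H$ be the pushforward of $\C$ along the point $K$. It has $\sltwo$ weight $a-a'$, and $\E H=0$. By (F2), any word in $\E,\F$ sends $H$ to the pushforward of a shifted line bundle from a proper quasi-smooth scheme. In particular the result has finite-dimensional total cohomology.

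We have $\F^{a+1}H=0$, since $K$ admits at most $a$ successive non-split extensions. By Lemma \ref{lem:div} and adjunction, $\F^aH$ is a sum of pushforwards of shifted line bundles from a thickening of the point $\Gr(a,a)$, so $R\Gamma(\F^aH)\ne0$. Applying $\dim R\Gamma$ to the isomorphisms (R4), the usual $\sltwo$ computation gives
$$0=\dim R\Gamma(\E\F^{a+1}H)=(a+1)\big((a-a')-a\big)\dim R\Gamma(\F^aH).$$
Thus $a'=0$. If $a=0$ then $E=K$ and $\RHom(S,E)=0$, which we excluded. So $a>0$.

By (R4), $\E\F H$ is a sum of $a$ even shifts of $H$, so $\chi(R\Gamma(\E\F H))\neq0$. On the other hand, $\Hom(K_\ell,S)$ has dimension $1$ and $\Ext^1(K_\ell,S)$ has dimension $b-1$. So $\E\F H$ is pushed forward from a shifted line bundle on a quasi-smooth scheme with truncation $\mathbb P^{a-1}$ and obstruction bundle $\mathcal V$ of rank $b-1$. The structure sheaf of this scheme has class $\sum_p(-1)^p\Lambda^p\mathcal V^\vee$, whose Chern character is divisible by $c_{b-1}(\mathcal V)$. If $b>a$ this vanishes, and Riemann-Roch gives $\chi=0$. Hence $b\le a$.
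\end{proof}

\section{Examples}\label{sec:examples}

\begin{Example}[Curves on an arbitrary surface]
Let $\Sigma$ be a smooth projective surface and $\cT=\Perf(\Sigma)$. Let $\{C_i\}_{i\in I}$ be any set of smooth rational curves with $C_i^2=-2$. Choose trivializations $\phi_i$ of $\omega_\Sigma|_{C_i}$. By Serre duality, $S_i=\cO_{C_i}(-1)$ is spherical for every object. The $S_i$ form a spherical collection with $c_{ij}=-C_i\cdot C_j$.

The space $\Ext^1(S_j,S_i)$ is a free module of rank one over the functions on $C_i\cap C_j$. Normalize $x_i$ by $\mathrm{tr}(\phi_ix_i)=1$. Graded symmetry of the trace gives $\beta_j(a,b)=-\beta_i\big((\phi_j/\phi_i)a,b\big)$. Therefore, up to a scalar,
\begin{equation}\label{eq:Qsurface}
Q_{ij}(u,v)=\prod_{p\in C_i\cap C_j}\big(\phi_i(p)u-\phi_j(p)v\big)^{(C_i\cdot C_j)_p}.
\end{equation}
For finite $I$, the largest admissible family contains every torsion-free sheaf on $\Sigma$.
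\end{Example}

\begin{Example}[One-dimensional sheaves]
Keep this notation, with $I$ possibly infinite. For $D\in\mathrm{NS}(\Sigma)$, let $\M_D$ be the stack of objects with $c_1=D$ of one of the following kinds, where $F$ is a sheaf of dimension at most $1$:
\begin{enumerate}
\item[(a)] $F$, where $\chi(F)=-1$ and all non-zero subsheaves have $\chi<0$;
\item[(b)] $F[-1]$, where $\chi(F)=1$ and all non-zero quotients have $\chi>0$.
\end{enumerate}
These conditions say that $F$ is stable, so they are open. For $D=0$ the sheaves $F$ are the skyscrapers $\cO_p$.

We check admissibility, writing $S=\cO_C(-1)$. Quotients of $S$ have $\chi\ge0$ and subsheaves have $\chi\le0$. So $\Hom(S,F)=0$ in case (a) and $\Hom(F,S)=0$ in case (b), which gives the vanishing in (A1).

In case (a), a non-split extension of $S$ by $F$ is again of kind (a), since a destabilizing subsheaf would split it. If $F\to S$ has image $\cO_C(-k)$, its kernel has $\chi=k-2$. So either $k=1$ and the kernel is of kind (a), or $F=\cO_C(-2)$ and the fibre is $\cO_p[-1]$.

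In case (b), a non-split extension of $F$ by $S$ again satisfies the condition in (b), since a destabilizing quotient would split it. A non-zero map $S\to F$ is either injective, with cokernel as in (b), or else $F=\cO_p$ and the kernel is $\cO_C(-2)$. This proves (A3).

Given $D$, choose $\lambda_0$ with $\la h_i,\lambda_0\ra=C_i\cdot D$, and put $\M(\lambda_0-\sum n_i\alpha_i)=\M_{D+\sum n_iC_i}$. Theorem \ref{thm:main} gives a 2-representation on the derived categories of these stacks. Yoshioka \cite{Y} used the same modifications to act on homology, for smooth moduli spaces and configurations of finite or affine type. Neither restriction is needed here, provided that the stacks carry their natural derived structure.
\end{Example}

\begin{Example}[Varying the parameters]
Take a line and a conic in $\mathbb P^2$ meeting transversally. Blow up three points on the line and six on the conic, away from the intersection. The proper transforms $C_0,C_1$ are $(-2)$-curves meeting twice, so $\g=\widehat{\mathfrak{sl}}_2$. For suitable $\phi_i$, formula \eqref{eq:Qsurface} reads
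$$Q_{01}(u,v)=(u-v)(u-zv),$$
where $z^{\pm1}$ is the class of $\omega_\Sigma$ in $\mathrm{Pic}^0(C_0\cup C_1)=\C^\times$. As the nine points move, $z$ takes every value. For $z\ne1$ the polynomial is not a square, so no rescaling of $u$ and $v$ turns it into the polynomial $(u-v)^2$ of the Nakajima varieties.
\end{Example}

\end{document}
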